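# Uniform relaxation and sharp uniform-in-time chaos for kinetic mean-field particles: necessary and sufficient conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guillin and Monmarché proved, under a weak-interaction and high-temperature condition, that mean-field kinetic Langevin particles relax at a rate independent of their number $N$. They deduced uniform-in-time propagation of chaos with an unspecified exponent. For smooth confining pair potentials we find the exact range of validity of their relaxation theorem: it holds if and only if the mean-field equilibrium is unique and non-degenerate. We then prove uniform-in-time propagation of chaos with the optimal rate $k^2/N^2$ in relative entropy for $k$ particles, again under a necessary and sufficient condition. No smallness, convexity or finite-rank structure is assumed.

## 1. Setting and results

Let $U:\mathbb R^d\times\mathbb R^d\to\mathbb R$ be symmetric, $\gamma>0$ and $\sigma=\sqrt{2\gamma}$. Any other temperature reduces to this one by rescaling. Put $b=-\nabla_1U$ and $b_\mu(x)=\int b(x,x')\mu(dx')$. A measure on phase space acts through its position marginal. The particles $Z_i=(X_i,Y_i)$ solve

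$$dX_i=Y_i\,dt,\qquad dY_i=(b_{\mu_t}(X_i)-\gamma Y_i)\,dt+\sigma\,dB_i,\qquad \mu_t=\frac1N\sum_{j=1}^N\delta_{Z_j(t)}. \tag{1}$$

Their semigroup $P^N_t$ has invariant law $\hat G_N=G_N\otimes\mathcal N(0,I)$, where

$$G_N\propto e^{-U_N},\qquad U_N(x)=\frac1{2N}\sum_{i,j}U(x_i,x_j).$$

The Vlasov–Fokker–Planck solution $m_t$ is the law at time $t$ of

$$dX=Y\,dt,\qquad dY=(b_{m_t}(X)-\gamma Y)\,dt+\sigma\,dB. \tag{2}$$

We write $m_t^{k,N}$ for the law of $(Z_1,\dots,Z_k)(t)$ when the $Z_i(0)$ are i.i.d. with law $m_0$. We write $H$ for relative entropy, $W_p$ for the Wasserstein distances, and LSI for log-Sobolev inequality.

**Standing assumption (A).** $U$ is smooth, its derivatives of each order $\ge2$ are bounded, and for some $a,a'>0$,

$$\iint x\cdot\nabla_1U(x,x')\,\mu(dx)\mu(dx')\ge a\,\mu(|x|^2)-a'\qquad\text{for all }\mu\in\mathcal P_2(\mathbb R^d).$$

The free energy is $\mathcal F(\mu)=\int\mu\log\mu+\frac12\iint U\,d\mu\,d\mu$. An *equilibrium* is a $\pi\in\mathcal P_2(\mathbb R^d)$ with $\pi\propto\exp(-\int U(\cdot,x')\pi(dx'))$. For an equilibrium, set $m_\pi=\pi\otimes\mathcal N(0,I)$ and

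$$\bar U(x,x')=\iint U\,d(\delta_x-\pi)\,d(\delta_{x'}-\pi),\qquad \mathsf Kh(x)=\int\bar U(x,x')h(x')\,\pi(dx').$$

The operator $\mathsf K$ is Hilbert–Schmidt on the mean-zero space $L^2_0(\pi)$, and $I+\mathsf K$ is the Hessian of $\mathcal F$ at $\pi$. We call $\pi$ *stable* if $I+\mathsf K$ is positive definite.

**Theorem 1.** *The following are equivalent.*

- *(a) There is exactly one equilibrium $\pi$, and it is stable.*
- *(b) The measures $G_N$ satisfy an LSI with a constant independent of $N$.*
- *(c) There are $C,\chi>0$ such that $H(\rho P^N_t|\hat G_N)\le Ce^{-\chi t}H(\rho|\hat G_N)$ for all $N$, $t$ and $\rho$.*

*In that case $W_2(m_t,m_\pi)\le Ce^{-ct}W_2(m_0,m_\pi)$ for all $m_0\in\mathcal P_2$.*

**Theorem 2.** *Let $m_0$ be sub-Gaussian, that is, $m_0(e^{\theta|z|^2})<\infty$ for some $\theta>0$. The following are equivalent.*

- *(i) $\mathcal F$ has a unique minimiser $\pi$, this minimiser is stable, and $m_t\to m_\pi$ weakly.*
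- *(ii) There is $C$ such that $\ \sup_{t\ge0}H(m_t^{k,N}|m_t^{\otimes k})\le Ck^2/N^2\ $ for all $1\le k\le N$.*

*In that case, for all $1\le k\le N$,*

$$\sup_{t\ge0}\Big(W_2(m_t^{k,N},m_t^{\otimes k})+\|m_t^{k,N}-m_t^{\otimes k}\|_{TV}\Big)\le C\frac kN, \tag{3}$$

$$H(m_t^{k,N}|m_\pi^{\otimes k})\le C\Big(ke^{-ct}+\frac{k^2}{N^2}\Big)\qquad(t\ge1). \tag{4}$$

Condition (i) allows other equilibria, in which case (b) and (c) fail.

**Corollary 3.** *Under (a), the bounds (ii), (3) and (4) hold for every sub-Gaussian $m_0$. This applies in particular:*

1. *under Assumption 1 of [GM];*
2. *if $\mu\mapsto\iint U\,d\mu\,d\mu$ is convex, whatever the strength of the interaction;*
3. *if $U=V(x)+V(x')+W(x-x')$ with $V$ strongly convex and $W$ convex, whatever the size of $W$.*

*Proof.* By Theorem 1, (a) implies (i). In case 1, in the notation of [GM],
$$x\cdot\nabla_1U(x,x')\ge(c_V+c_W)|x|^2-\|\nabla^2_{x,x'}W\|_\infty|x||x'|-C|x|.$$
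This gives (A), and (b) is [GM, Proposition 1]. In case 2, $\mathsf K\ge0$, and (6) below shows that every equilibrium is the strict global minimiser. In case 3, (b) follows from the Bakry–Émery criterion. ∎

The rate in (ii) is optimal. Take $d=1$ and $U=\frac12(x^2+x'^2)+\kappa xx'$ with $\kappa>0$. Then $\pi=\mathcal N(0,1)$. The $k$-marginal of $G_N$ is a centred Gaussian whose covariance has the eigenvalue $1-\frac{\kappa k}{(1+\kappa)N}$. Its entropy relative to $\pi^{\otimes k}$ is therefore at least $ck^2/N^2$.

### Previous results and what is new

**Relaxation.** Statement (c) is the main estimate of Guillin and Monmarché [GM, Theorem 2]. They prove it under a Zegarlinski-type smallness condition from [GLWZ]. Uniform LSIs were later obtained for flat-convex energies [SW, CNZ], for perturbations of these [M2], and under a criterion on a coarse-grained free energy [BBD].

Delgadino, Gvalani, Pavliotis and Smith [DGPS] conjectured that the uniform LSI is governed by the Polyak–Łojasiewicz (PŁ) inequality for $\mathcal F$. The strongest result I know is Monmarché's [M3]. It shows that PŁ and uniqueness of the minimiser imply (b) when the concave part of the energy depends on *finitely many* linear statistics. That class contains non-pairwise energies, but not a general pair potential, such as an attractive Gaussian kernel. Theorem 1 removes the finite-rank restriction for pair potentials, and it assumes no functional inequality.

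**Chaos.** [GM, Corollary 5] bounds the distances in (3) by $K\sqrt k\,N^{-\kappa}$ with an unspecified $\kappa>0$, and the authors ask for the sharp speed. Later uniform-in-time kinetic results [GLM, Sc, CLRW, GWX] use smallness or convexity conditions and do not go beyond order $N^{-1/2}$ in distance. Bernou and Duerinckx [BD] obtain optimal orders in $N$ in weak norms, for weak interactions.

The rate $k^2/N^2$ was discovered by Lacker [La] on finite time intervals. It was made uniform in time for overdamped dynamics with small interaction [LL, MRW, AL], and it was proved for a class of Gibbs measures without smallness [RW]. Arnese and Lacker [AL] state the removal of smallness in the dynamical problem as open, even for convex potentials. For overdamped dynamics on the torus there are also weak $O(1/N)$ errors under linear stability [DT], and qualitative uniform chaos on the circle in the basin of the global minimiser [Ba].

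Theorem 2 gives the optimal uniform-in-time entropic rate for the kinetic system with no smallness, and it identifies exactly when this rate holds.

**Limitations.** Our constants are not explicit. Theorem 2 needs a sub-Gaussian $m_0$, whereas [GM] needs only a second moment. We do not identify the limit of the LSI constants.

**Methods.** For Theorem 1 we tighten a defective LSI, as in [SW], but we obtain the defective LSI and the spectral gap by different arguments. For Theorem 2 we condition on the tagged particles, as in [La]. We replace the BBGKY hierarchy by a filtering equation: the conditional mean of the force fluctuation solves the linearised mean-field equation with a source of size $\sqrt k/N$. The use of linearised stability follows [DT, BD].

**Conventions.** Constants $c,C>0$ never depend on $N$, $k$ or time, unless indicated. We write $\langle z\rangle=(1+|z|^2)^{1/2}$, and $\mu_x$ or $\mu_z$ for the empirical measure of a configuration.

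## 2. Static preliminaries

Applying (A) to empirical measures and integrating along rays gives

$$\|\nabla^2U_N\|\le C,\qquad x\cdot\nabla U_N\ge a|x|^2-a'N,\qquad c|x|^2-CN\le U_N\le C|x|^2+CN. \tag{5}$$

Taking $\mu=\varepsilon\delta_x+(1-\varepsilon)\delta_0$ in (A), with $\varepsilon$ small and fixed, gives one-particle bounds of the same form for $U(\cdot,0)$. Also, $\|\nabla^j(b_\mu-b_\nu)\|_\infty\le C_jW_1(\mu,\nu)$ for all $j\ge0$.

Hence every equilibrium has the form $e^{-\Phi}$ with $\nabla^2\Phi$ bounded and $x\cdot\nabla\Phi\ge c|x|^2-C$. Such a measure has Gaussian tails and satisfies an LSI [CGW].

By (5), the sublevel sets of $\mathcal F$ have bounded second moments, so minimisers exist by lower semicontinuity. They are equilibria. Indeed, if $\nu\propto\exp(-\int U(\cdot,x')\mu(dx'))$, convexity of the entropy gives $\mathcal F((1-s)\mu+s\nu)-\mathcal F(\mu)\le-sH(\mu|\nu)+O(s^2)$.

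Given an equilibrium $\pi$, put $\mathcal U(\mu)=\frac12\iint\bar U\,d\mu\,d\mu$ and $Q_N(x)=N\mathcal U(\mu_x)$. Since $\nabla_1\nabla_2U$ is bounded, $|\bar U|\le C\langle x\rangle\langle x'\rangle$ and $\mathcal U$ is $W_1$-continuous. Direct computation gives

$$\mathcal F(\mu)-\mathcal F(\pi)=H(\mu|\pi)+\mathcal U(\mu),\qquad G_N=\mathcal Z_N^{-1}e^{-Q_N}\pi^{\otimes N}. \tag{6}$$

The mean $\pi^{\otimes N}(Q_N)=\frac12\int\bar U(x,x)\,d\pi$ does not depend on $N$. So $\log\mathcal Z_N\ge-C$ by Jensen's inequality.

**Lemma 4.**

1. *The set $\mathcal M=\{m_\pi:\pi\text{ minimises }\mathcal F\}$ is $W_1$-compact, and $\hat G_N(W_1(\mu_z,\mathcal M)\ge\varepsilon)\le C_\varepsilon e^{-c_\varepsilon N}$ for every $\varepsilon>0$.*
2. *If $\pi$ is an equilibrium and $\sup_N\mathcal Z_N<\infty$, then $\pi$ is stable.*

*Proof.* (1) Fix a minimiser $\pi$. Sanov's theorem for $m_\pi$ holds in the $W_1$ topology, because $m_\pi$ has all exponential moments [WWW]. By (5) and $|Q_N|\le C(N+|x|^2)$, we have $\pi^{\otimes N}(e^{-(1+\delta)Q_N})\le e^{CN}$ for small $\delta$. Varadhan's lemma then gives the large deviation upper bound under $\hat G_N$ with rate function

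$$H(m|m_\pi)+\mathcal U(m)=\mathcal F(m^x)-\min\mathcal F+H\big(m\,|\,m^x\otimes\mathcal N(0,I)\big),$$

where $m^x$ is the position marginal. This function has $W_1$-compact sublevel sets and vanishes exactly on $\mathcal M$.

(2) Let $\lambda_j$ be the eigenvalues of $\mathsf K$, and let $\zeta_j$ be independent standard Gaussians. By the limit theorem for degenerate U-statistics [Se, §5.5.2], $Q_N$ converges in law under $\pi^{\otimes N}$ to a constant plus $\frac12\sum_j\lambda_j(\zeta_j^2-1)$. Fatou's lemma and independence give $\mathbb Ee^{-\lambda_j\zeta_j^2/2}<\infty$. Thus $\lambda_j>-1$ for every $j$. ∎

We will also use a smoothing formula. Let $\Lambda=(1-\Delta)^{d+1}$ on $\mathbb R^d$, and let $\Gamma$ be its Bessel kernel. Then $\Gamma\in C^1$ and $|\Gamma|+|\nabla\Gamma|\le Ce^{-|x|/2}$. For smooth $\varphi$ with polynomially bounded derivatives,

$$\varphi(x)=\int\Gamma(x-u)\,\Lambda\varphi(u)\,du. \tag{7}$$

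## 3. Proof of Theorem 1

### 3.1. (a) implies (b)

For $x\in\mathbb R^{dN}$ write $\eta=\mu_x-\pi$, $\xi=b_{\mu_x}-b_\pi$, $M=|x|^2/N$, and

$$R=\sqrt N\,\sup\{\eta(\varphi):\ \|\nabla^j\varphi\|_\infty\le1\text{ for }1\le j\le2d+2\}.$$

The function $R$ is 1-Lipschitz, and $R^2\le CN(1+M)$. By (7), $R\le C\sqrt N\int\langle u\rangle\,|\eta(\Gamma(\cdot-u))|\,du$. A variance bound therefore gives $\pi^{\otimes N}(R)\le C$. The LSI for $\pi^{\otimes N}$ and Herbst's argument give

$$\pi^{\otimes N}(e^{cR^2})\le C. \tag{8}$$

By (A), $\|\nabla^j\xi\|_\infty\le C_jR/\sqrt N$ for all $j\ge0$. Moreover $2\mathcal U(\mu_x)=\eta(\varphi)$ for a function $\varphi$ with $\nabla\varphi=-\xi$. Hence $|Q_N|\le CR^2$.

Fix $f\in C_c^\infty$ with $G_N(f^2)=1$. Let $\mathbb E$ denote expectation under $\rho=f^2G_N$, and put

$$h=H(\rho|\pi^{\otimes N})<\infty,\qquad J=1+G_N(|\nabla f|^2).$$

By (8) and the entropy inequality,

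$$\mathbb ER^2\le C(h+1). \tag{9}$$

Steps 1–5 show that $h\le CJ$.

**Step 1: large configurations.** For every compactly supported Lipschitz $g$, integration by parts gives
$$G_N\big((x\cdot\nabla U_N-Nd)g^2\big)=2G_N(g\,x\cdot\nabla g).$$
By (5) and Young's inequality, $G_N((|x|^2-M_0N)g^2)\le CG_N(|\nabla g|^2)$ for some $M_0\ge1$.

Take $g=f\chi(\sqrt M)$, where the Lipschitz cutoff vanishes for $M\le2M_0$ and equals $1$ for $M\ge M_1:=8M_0$. We obtain

$$\mathbb E[NM\,\mathbf 1_{M>M_1}]\le CJ. \tag{10}$$

**Step 2: approximate stationarity.** For $w\in C_c^\infty(\mathbb R^d;\mathbb R^d)$ set $D(w,\mu)=-\mu(w\cdot b_\mu+\operatorname{div}w)$. With $v=N^{-1/2}(w(x_i))_{i\le N}$, we have

$$S:=v\cdot\nabla U_N-\operatorname{div}v=\sqrt N\,D(w,\mu_x),\qquad |v|\le C_w,\qquad|\nabla S|\le C_w(1+\sqrt M).$$

Integration by parts gives $\mathbb ES^2=\mathbb E[v\cdot\nabla S]+2G_N(Sf\,v\cdot\nabla f)$. By Young's inequality and (10),

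$$\mathbb E[N\,D(w,\mu_x)^2]\le C_wJ. \tag{11}$$

**Step 3: away from $\pi$.** Let $\Omega_\delta=\{M\le M_1,\ W_1(\mu_x,\pi)<\delta\}$. The set $\{\mu:\mu(|x|^2)\le M_1,\ W_1(\mu,\pi)\ge\delta\}$ is $W_1$-compact, and by (a) it contains no equilibrium.

Each $D(w,\cdot)$ is $W_1$-continuous, and $D(\cdot,\mu)\equiv0$ only if $\mu$ is an equilibrium. Hence finitely many fields $w_l$ satisfy $\sum_lD(w_l,\mu)^2\ge1$ on this set. Now (10) and (11) give

$$\mathbb E[R^2\mathbf 1_{\Omega_\delta^c}]\le C_\delta J. \tag{12}$$

**Step 4: near $\pi$.** We claim that for each Lipschitz $\varphi$, each $\varepsilon>0$, and all small enough $\delta$,

$$\mathbb E[N\eta(\varphi)^2\mathbf 1_{\Omega_\delta}]\le13\varepsilon h+C_{\varphi,\varepsilon}J. \tag{13}$$

Put $\nabla^*w=-w\cdot b_\pi-\operatorname{div}w$. Integrating by parts under $\pi$ gives $-\pi(w\cdot\xi)=\eta(\mathsf K\nabla^*w)$. Therefore

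$$D(w,\mu_x)=\eta\big((I+\mathsf K)\nabla^*w\big)-\eta(w\cdot\xi).$$

The functions $\nabla^*w$ are dense in $L^2_0(\pi)$, because a function orthogonal to all of them has zero gradient. By stability, $I+\mathsf K$ is invertible. So we can choose $w$ such that the Lipschitz function
$$\psi=\varphi-\pi(\varphi)-(I+\mathsf K)\nabla^*w$$
satisfies $\pi(\psi^2)<\varepsilon$. Then

$$\eta(\varphi)=D(w,\mu_x)+\eta(w\cdot\xi)+\eta(\psi).$$

The first term is controlled by (11). For the second, on $\Omega_\delta$ we have $\sqrt N|\eta(w\cdot\xi)|\le\sqrt N\,\mathrm{Lip}(w\cdot\xi)\,\delta\le C_w\delta R$.

For the third, $\log\pi(e^{\lambda\psi})\le\varepsilon\lambda^2/2$ for small $|\lambda|$. Hence there is $s_0>0$ with $\pi^{\otimes N}(|\eta(\psi)|>s)\le2e^{-Ns^2/(2\varepsilon)}$ for $s\le s_0$. If $\delta\,\mathrm{Lip}(\psi)\le s_0$, it follows that

$$\pi^{\otimes N}\Big(\exp\big(N\eta(\psi)^2\mathbf 1_{\Omega_\delta}/(4\varepsilon)\big)\Big)\le3.$$

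The entropy inequality gives $\mathbb E[N\eta(\psi)^2\mathbf 1_{\Omega_\delta}]\le4\varepsilon(h+\log3)$. Adding the three contributions and using (9) proves (13) for small $\delta$.

**Step 5: closing the estimate.** We have $\nabla_i\log(dG_N/d\pi^{\otimes N})=\xi(x_i)$. So the LSI for $\pi^{\otimes N}$ gives

$$h\le CJ+C\,\mathbb E\sum_i|\xi(x_i)|^2.$$

Let $\{u_l\}$ be a finite $r$-net of the ball of radius $1/r$. On $\Omega_\delta$, at most $M_1r^2N$ particles lie outside this ball. Using the bounds on $\xi$ and $\nabla\xi$,

$$\sum_i|\xi(x_i)|^2\le Cr^2R^2+2N\sum_l|\xi(u_l)|^2\mathbf 1_{\Omega_\delta}+CR^2\mathbf 1_{\Omega_\delta^c},$$

with $C$ independent of $r$ and $\delta$.

By (9), we can fix $r$ so that the first term contributes at most $(h+1)/4$. Next, apply (13) to the finitely many components of the functions $b(u_l,\cdot)$. For small $\varepsilon$ and $\delta$, the second term contributes at most $h/4+CJ$. The third is bounded by (12). Thus $h\le CJ$.

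**Step 6: defective LSI and comparison of measures.** By (9), homogeneity and approximation,
$$G_N(R^2f^2)\le C_1G_N(f^2+|\nabla f|^2)$$
for all bounded Lipschitz $f$. Take $f=e^{\varepsilon(R\wedge n)^2/2}$ with $C_1\varepsilon^2\le\frac12$. Then $G_N(R^2f^2)\le2C_1G_N(f^2)$. Splitting at $R^2=4C_1$ gives $G_N(f^2)\le2e^{4\varepsilon C_1}$. Letting $n\to\infty$,

$$G_N(e^{cR^2})\le C. \tag{14}$$

By Jensen's inequality, $-\log\mathcal Z_N=\log G_N(e^{Q_N})\ge-C$. Therefore $|\log(dG_N/d\pi^{\otimes N})|\le C(1+R^2)$. This has two consequences.

First, $H(\rho|G_N)\le h+C\,\mathbb E(1+R^2)\le CJ$. This is a defective LSI with constants independent of $N$.

Second, by Hölder's inequality, (8) and (14), there is $p>1$ independent of $N$ such that, for all $g\ge0$,

$$G_N(g)\le C\,\pi^{\otimes N}(g^p)^{1/p},\qquad\pi^{\otimes N}(g)\le C\,G_N(g^p)^{1/p}. \tag{15}$$

**Step 7: spectral gap.** Let $T_t$ be the semigroup generated by $\Delta-\nabla U_N\cdot\nabla$. By (5) its spectrum is discrete. Let $\lambda$ be the spectral gap and $g$ a corresponding normalised eigenfunction. We may assume $\lambda\le1$.

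By Gross's theorem, the defective LSI gives $\|T_{t_q}\|_{2\to q}\le C_q$ for each $q<\infty$, with $t_q$ and $C_q$ independent of $N$ [BGL, §5.2]. The Hessian bound gives $|\nabla g|=e^{\lambda t}|\nabla T_tg|\le e^{Ct}T_t|\nabla g|$. Hence $\|\nabla g\|_{L^q(G_N)}\le C_q\sqrt\lambda$.

The LSI for $\pi^{\otimes N}$ implies the dimension-free $L^s$ Poincaré inequality for $s\ge2$ [AS]. Together with (15), this gives

$$1\le\|g-\pi^{\otimes N}(g)\|_{L^2(G_N)}\le C\|g-\pi^{\otimes N}(g)\|_{L^{2p}(\pi^{\otimes N})}\le C\|\nabla g\|_{L^{2p}(\pi^{\otimes N})}\le C\|\nabla g\|_{L^{2p^2}(G_N)}\le C\sqrt\lambda.$$

So $\lambda\ge c$. A defective LSI and a spectral gap imply an LSI [BGL, §5.1]. This proves (b).

### 3.2. The other implications

**(b) implies (a).** Let $\pi$ be any equilibrium. The Fisher information of $\pi^{\otimes N}$ relative to $G_N$ is $\pi^{\otimes N}(\sum_i|\xi(x_i)|^2)$. It is bounded by (8), which did not use (a). The LSI and Talagrand's inequality give

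$$H(\pi^{\otimes N}|G_N)+W_2^2(\pi^{\otimes N},G_N)\le C. \tag{16}$$

Any two equilibria thus satisfy $\sqrt N\,W_2(\pi,\pi')\le C$ for all $N$, so they coincide. Also $\log\mathcal Z_N=H(\pi^{\otimes N}|G_N)-\pi^{\otimes N}(Q_N)\le C$. By Lemma 4, $\pi$ is stable.

**(b) implies (c).** We use the following known result, which is the content of the proof of [GM, Theorem 2] and rests on [M1, GW]. Suppose a potential has bounded Hessian and its Gibbs measure satisfies an LSI. Then the kinetic Langevin semigroup reduces both the entropy and the $W_2$ distance to equilibrium by a factor $Ce^{-ct}$. The constants depend only on $\gamma$, the Hessian bound and the LSI constant. With (5), this gives (c).

Synchronous coupling gives $W_2(m_t^{N,N},m_t^{\otimes N})\le C_t$ [Sz]. With (16),
$$\sqrt N\,W_2(m_t,m_\pi)\le C_t+C+Ce^{-ct}\sqrt N\,W_2(m_0,m_\pi).$$
Letting $N\to\infty$ proves the last assertion of the theorem.

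**(c) implies (b).** For a Markov kernel $P$ and a probability measure $\nu$,

$$\mathrm{Ent}_{\nu P}(f^2)=\int\mathrm{Ent}_{P(z,\cdot)}(f^2)\,\nu(dz)+\mathrm{Ent}_\nu(Pf^2). \tag{17}$$

Take $\nu=\hat G_N$ and $P=P^N_T$, with $Ce^{-\chi T}\le\frac12$. The operator $P^N_T$ is conjugate to its adjoint by $y\mapsto-y$. So the last term is at most half the left side.

Each $P_T^N(z,\cdot)$ is the image of Wiener measure under a map that is Lipschitz along Cameron–Martin directions, uniformly in $N$ and $z$. It therefore satisfies an LSI with a constant $C_T$. Now (17) gives (b). ∎

## 4. The linear one-particle dynamics

From now on $m_0$ is sub-Gaussian. Let $P_{s,t}$ be the transition kernel of (2), with the flow $(m_t)$ regarded as given. Put $M_t=\mu_t(|z|^2)$.

This section does not use (i). It applies in particular to a stationary flow $m_t\equiv m_\pi$, whose semigroup we denote by $P_t$.

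**Lemma 5.** *There is $\theta>0$ such that, for all $p\ge1$, all $N$ and all $s\le t$,*

$$\mathbb Ee^{\theta NM_t}\le e^{CN},\qquad\mathbb E|Z_1(t)|^p\le C_p,\qquad m_t(e^{\theta|z|^2})\le C,$$
$$P_{s,t}(e^{\theta|\cdot|^2})(z)\le C\exp\big(Ce^{-c(t-s)}|z|^2\big).$$

*Proof.* Let $(\Psi,n)$ be $(U_N,N)$ or $(U(\cdot,0),1)$. Consider Langevin dynamics with force $-\nabla\Psi+u_t$, where $u$ is adapted. For small $\varepsilon$ and large $C_0$, the function
$$\mathcal L=\Psi(x)+\tfrac12|y|^2+\varepsilon x\cdot y+C_0n$$
is comparable to $n+|z|^2$. By (5) and Itô's formula,

$$d\mathcal L\le(-c\mathcal L+Cn+C|u_t|^2)\,dt+d\mathfrak m_t,\qquad d[\mathfrak m]_t\le C\mathcal L\,dt, \tag{18}$$

where $\mathfrak m$ is a local martingale.

With $n=N$ and $u=0$, Itô's formula for $e^{\theta'\mathcal L}$, with $\theta'$ small, gives the first bound. In particular all moments of $M_t$ are bounded.

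Particle 1 corresponds to $n=1$ and $|u_t|^2\le CM_t$. Itô's formula for $\mathcal L^p$ gives the second bound. Letting $N\to\infty$ shows that $\sup_tm_t(|z|^2)<\infty$.

Hence (2) corresponds to $n=1$ and a bounded $u$. For $\theta_r=\theta'e^{-c(t-r)/2}$ with $\theta'$ small, the process $\exp(\theta_r\mathcal L_r-C\int_s^r\theta_\tau\, d\tau)$ is a supermartingale on $[s,t]$. This gives the last two bounds. ∎

Call a process in $\mathbb R^{2dk}$ *$v$-forced* if it solves $k$ copies of (2), with independent noises, and with an additional adapted force $v_t\in\mathbb R^{dk}$ in the velocity equation. Let $\rho_t$ be its law at time $t$. Compare its path law on $[s,t]$ with that of the unforced dynamics started from $\nu$ at time $s$. By Girsanov's theorem, the relative entropy is at most

$$H(\rho_s|\nu)+\frac1{2\sigma^2}\int_s^t\mathbb E|v_r|^2\,dr. \tag{19}$$

Let $\mathcal C^j_p$ be the set of $C^j$ functions with $|\nabla^ig|\le\langle z\rangle^p$ for $0\le i\le j$.

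**Lemma 6.**

1. *For $p\ge2$ and $g\ge0$, $\ (P_{t,t+1}g(z))^p\le e^{C|z-z'|^2}P_{t,t+1}(g^p)(z')$. The same holds for $P_1^N$. The constant $C$ is independent of $p$ and $N$.*
2. *For $p\ge1$ and $|g|\le\langle z\rangle^p$, $\ |P_{s,t}g(z)-m_t(g)|\le C_pe^{-c_p(t-s)}\langle z\rangle^p$.*
3. *For $j\in\{1,2\}$ and $g\in\mathcal C_p^j$, $\ |\nabla^jP_{s,t}g(z)|\le C_pe^{-c_p(t-s)}\langle z\rangle^p$.*
4. *A $v$-forced process satisfies $H(\rho_1|\nu P_{0,1}^{\otimes k})\le CW_2^2(\rho_0,\nu)+C\int_0^1\mathbb E|v_r|^2dr$.*

*Proof.* We use the coupling of [GW]. Given a phase-space vector $h$, let $\vartheta$ be the cubic polynomial on a unit time interval such that $(\vartheta,\dot\vartheta)$ equals $h$ at the start and $0$ at the end.

If $Z$ starts from $z$, then $Z+(\vartheta,\dot\vartheta)$ starts from $z+h$ and has the same endpoint. It solves the same equation with the additional force

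$$\sigma u^h_r=\ddot\vartheta+\gamma\dot\vartheta+b_{m_r}(X)-b_{m_r}(X+\vartheta).$$

We have $|u^h|\le C|h|$, where $C$ depends only on $\gamma$ and the Lipschitz constant of the force. Choosing $h$ from an optimal coupling and using (19) gives part 4.

Girsanov's theorem also gives
$$P_{t,t+1}g(z+h)=\mathbb E\Big[g(Z_{t+1})\exp\Big(-\int u^h\cdot dB-\tfrac12\int|u^h|^2\Big)\Big].$$
Hölder's inequality gives part 1. The derivatives of $u^h$ in $h$ are bounded, so differentiating at $h=0$ gives

$$|\nabla^jP_{t,t+1}g|\le C(P_{t,t+1}g^2)^{1/2},\qquad j=1,2. \tag{20}$$

By part 1, the kernels $P_{t,t+1}(z,\cdot)$ and $P_{t,t+1}(z',\cdot)$ overlap uniformly for $z,z'$ in any fixed ball. By (18), $P_{t,t+1}\mathcal L^{p/2}\le\kappa\mathcal L^{p/2}+C$ with $\kappa<1$. Under these two conditions, the proof of Harris' theorem in [HM] shows that each kernel strictly contracts one fixed weighted oscillation seminorm, by a factor independent of $t$. Composing the kernels gives part 2.

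For $t-s\ge1$, part 3 follows from (20) applied to $P_{s+1,t}g-m_t(g)$. For $t-s\le1$, differentiate the stochastic flow, whose first two derivatives are bounded. ∎

For fixed $N$, the same Harris argument gives $m_t^{N,N}\to\hat G_N$ in total variation. So the particle moment bounds of Lemma 5 also hold under $\hat G_N$.

The next lemma shows that the product dynamics forgets perturbations at a rate independent of $k$. The route from a Harnack inequality to hypercontractivity is due to F.-Y. Wang [Wa]; see also [HKMR].

**Lemma 7.** *There is $T>0$ such that the following hold for all $t\ge0$ and all $k$.*

1. *$\|P_{t,t+T}g-m_{t+T}(g)\|_{L^4(m_t)}\le\frac12\|g\|_{L^2(m_{t+T})}$.*
2. *Every $v$-forced process satisfies*
$$H(\rho_{t+T}|m_{t+T}^{\otimes k})\le\tfrac12H(\rho_t|m_t^{\otimes k})+\sigma^{-2}\int_t^{t+T}\mathbb E|v_r|^2dr.$$
3. *$m_{t+T}$ satisfies an LSI with a constant independent of $t$.*

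*Proof.* (1) Write $\|P_{s,t}\|_{p\to q}$ for the norm from $L^p(m_t)$ to $L^q(m_s)$. It equals $1$ when $p=q$.

Integrate Lemma 6(1) in $z'$ over a fixed ball of $m_{t-1}$-mass at least $\frac12$. This gives
$$|P_{t-1,t}g(z)|\le e^{C\langle z\rangle^2/p}\|g\|_{L^p(m_t)}.$$
Fix $p\ge4$ with $C/p\le\theta$. By Lemma 5,
$$|P_{s,t}g(z)|\le C\exp\big(Ce^{-c(t-s)}|z|^2\big)\|g\|_{L^p(m_t)}\qquad(t-s\ge1).$$
So $\sup_s\|P_{s,s+T_1}\|_{p\to2p}<\infty$ for large $T_1$.

Interpolation with $L^1$ gives a bound from $L^r$ to $L^{\tilde r}$ for $r\le p$, where $1-\frac1{\tilde r}=\frac{2p-1}{2p-2}(1-\frac1r)$. Finitely many compositions therefore give $\sup_s\|P_{s,s+T_2}\|_{2\to4}<\infty$ for some $T_2$.

By Lemma 6(2), $\|P_{s,t}-m_t\|_{\infty\to2}\le Ce^{-c(t-s)}$. Interpolation with $L^2$ gives $\|P_{s,t}-m_t\|_{4\to2}\le Ce^{-c(t-s)/2}$. Composing $L^2\to L^4\to L^2\to L^4$, with a long middle interval, proves part 1.

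(2) Write $g=\alpha+g_0$, where $\alpha$ is constant and $g_0$ is centred with $L^2$ norm $\beta$. By part 1,

$$\|P_{t,t+T}g\|_4^4\le\alpha^4+\tfrac32\alpha^2\beta^2+\tfrac12|\alpha|\beta^3+\tfrac1{16}\beta^4\le(\alpha^2+\beta^2)^2.$$

Thus $\|P_{t,t+T}\|_{2\to4}\le1$. By Minkowski's inequality the same bound holds for $P_{t,t+T}^{\otimes k}$.

Let $\mathsf Q(dz,dz')=m_t^{\otimes k}(dz)P^{\otimes k}_{t,t+T}(z,dz')$. For bounded $\varphi$ and $\psi$, Hölder's inequality gives

$$\mathsf Q\big(e^{3\varphi(z)/4+\psi(z')/2}\big)\le m_t^{\otimes k}(e^\varphi)^{3/4}\,m_{t+T}^{\otimes k}(e^\psi)^{1/2}.$$

By the variational formula for entropy, every law $\mathsf R$ with marginals $\rho,\rho'$ satisfies

$$\tfrac34H(\rho|m_t^{\otimes k})+\tfrac12H(\rho'|m_{t+T}^{\otimes k})\le H(\mathsf R|\mathsf Q). \tag{21}$$

Take $\mathsf R$ to be the joint law of the forced process at times $t$ and $t+T$. Then (19) gives part 2.

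(3) Take $k=1$ and $\mathsf R=f^2(z')\mathsf Q$ in (21). This gives $\mathrm{Ent}_{m_t}(P_{t,t+T}f^2)\le\frac23\mathrm{Ent}_{m_{t+T}}(f^2)$. Conclude with (17), as in §3.2. ∎

## 5. Stability of the linearised equation

**In Sections 5–7 we assume (i).** By Lemma 5, $m_t\to m_\pi$ in $W_2$.

Put $f_x(z')=b(x,x')-b(x,0)$, so that $b_\mu(x)-b_\nu(x)=(\mu-\nu)(f_x)$. For each multi-index $\alpha$, the components of $\partial_x^\alpha f_x$ lie in $C_\alpha\,\mathcal C^2_1$, uniformly in $x$.

Let $\nu_s$ be either the flow $m_s$ or the constant flow $m_\pi$. For a time-dependent vector field $u_s$ on $\mathbb R^d$, define

$$(\mathcal Vu)_t(x)=\int_0^t\nu_s\big(u_s\cdot\nabla_yP_{s,t}f_x\big)\,ds.$$

**Lemma 8.** *There are $\lambda_0>0$ and $C$ with the following property. If $u$ is bounded and measurable on $[0,t_1]\times\mathbb R^d$ and $u=\mathcal Vu+g$, then*

$$\sup_{t\le t_1}e^{\lambda t}\|u_t\|_\infty\le C\sup_{t\le t_1}e^{\lambda t}\|g_t\|_\infty\qquad(0\le\lambda\le\lambda_0).$$

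*Proof.* **Step 1: the linearised semigroup.** Work in $L_0^2(m_\pi)$. The adjoint semigroup $P_t^*$ has generator

$$\mathsf A=-y\cdot\nabla_x-(b_\pi+\gamma y)\cdot\nabla_y+\gamma\Delta_y.$$

By Lemma 7(1), $\|P_t^*\|\le Ce^{-ct}$. Smooth functions with polynomially bounded derivatives form an invariant dense subspace, hence a core. So $\mathrm{Re}\,(\phi,\mathsf A\phi)=-\gamma\|\nabla_y\phi\|^2$ on the domain of $\mathsf A$.

Extend $\mathsf K$ to $L^2_0(m_\pi)$ by first integrating out $y$. Then $I+\mathsf K$ is still positive definite. Set

$$\Xi h(x)=m_\pi(f_xh)=-\nabla\mathsf Kh(x),\qquad\mathsf Bh=y\cdot\Xi h=\mathsf A\mathsf Kh.$$

We have $\|\Xi h\|_\infty\le C\|h\|$, and $\mathsf B$ is Hilbert–Schmidt. A compact perturbation of a generator does not change the essential growth bound [EN, §IV.2]. So $e^{t(\mathsf A+\mathsf B)}$ decays exponentially unless $(\mathsf A+\mathsf B)h=\zeta h$ for some $h\ne0$ with $\mathrm{Re}\,\zeta\ge0$.

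For such an $h$, put $\phi=(I+\mathsf K)h$. Then $\mathsf A\phi=\zeta h$, and

$$0\le\mathrm{Re}\,\zeta\ (h,(I+\mathsf K)h)=-\gamma\|\nabla_y\phi\|^2.$$

Thus $\phi$ and $h=\phi-\mathsf Kh$ depend only on $x$. The equation becomes $\zeta h=-y\cdot\nabla_x\phi$, which forces $\nabla_x\phi=0$. Then $\phi=0$ and $h=0$, a contradiction. Hence $\|e^{t(\mathsf A+\mathsf B)}\|\le Ce^{-ct}$.

**Step 2: the stationary equation.** Define $\mathcal V_\infty$ like $\mathcal V$, with $P_{t-s}$ and $m_\pi$ in place of $P_{s,t}$ and $\nu_s$. Suppose $u=\mathcal V_\infty u+g$, and put $h_t=\int_0^tP^*_{t-s}(y\cdot u_s)\,ds$.

Gaussian integration by parts in $y$ gives $(\mathcal V_\infty u)_t=\Xi h_t$. So $h_t=\int_0^tP_{t-s}^*(\mathsf Bh_s+y\cdot g_s)\,ds$, and therefore

$$h_t=\int_0^te^{(t-s)(\mathsf A+\mathsf B)}(y\cdot g_s)\,ds.$$

This proves the lemma for $\mathcal V_\infty$, with some constant $C_\infty$.

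**Step 3: perturbation.** We have $\|((\mathcal V-\mathcal V_\infty)u)_t\|_\infty\le\int_0^t\kappa(s,t-s)\|u_s\|_\infty\,ds$, where

$$\kappa(s,\tau)=\sup_x\big\|(\nabla_yP_{s,s+\tau}f_x)\,\nu_s-(\nabla_yP_\tau f_x)\,m_\pi\big\|_{TV}.$$

By Lemma 6(3), $\kappa(s,\tau)\le Ce^{-c\tau}$.

Let $\delta_s=\sup_{r\ge s}W_1(m_r,m_\pi)$, which tends to $0$. After time $s$, the two forces differ by at most $C\delta_s$ in $C^1$. Comparing the flows and their Jacobians gives
$$|\nabla P_{s,s+\tau}f_x-\nabla P_\tau f_x|\le Ce^{C\tau}\delta_s,\qquad|\nabla P_\tau f_x|\le Ce^{C\tau}.$$
Moreover, (19), Pinsker's inequality and Lemma 6(2) give $\|m_{s+\tau}-m_\pi\|_{TV}\le C\sqrt\tau\,\delta_s+Ce^{-c\tau}$. So $m_s\to m_\pi$ in total variation. It follows that $\kappa(s,\tau)\to0$ as $s\to\infty$, locally uniformly in $\tau$.

For small $\lambda_0$ we can therefore choose $s_0$ with
$$\sup_{t\ge s_0}\int_{s_0}^t\kappa(s,t-s)e^{\lambda_0(t-s)}ds\le\frac1{2C_\infty}.$$
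On $[0,s_0]$, Grönwall's lemma bounds $u$ by $C\sup|g|$. Apply Step 2 to $u=\mathcal V_\infty u+[g+(\mathcal V-\mathcal V_\infty)u]$, and absorb the contribution of $s\ge s_0$ into the left side. ∎

Write $\|\cdot\|_q$ for the $L^q$ norm of a random variable. For a smooth random field $u$ on $\mathbb R^d$, set

$$\mathbf N_q(u)=\max_{|\alpha|\le2d+2}\sup_x\|\partial^\alpha u(x)\|_q,\qquad[u]=\sup_x\langle x\rangle^{-1/2}(|u(x)|+|\nabla u(x)|).$$

By (7) and Hölder's inequality, $[u]^q\le C\int\langle x\rangle^{-q/2}|\Lambda u|^q\,dx$. Hence

$$\|[u]\|_q\le C_q\mathbf N_q(u)\qquad(q>2d). \tag{22}$$

Lemma 8 extends to random fields. If $u=\mathcal Vu+g$ and $\sup_t\mathbf N_q(u_t)<\infty$, then

$$\sup_t\mathbf N_q(u_t)\le C\sup_t\mathbf N_q(g_t). \tag{23}$$

For $\alpha=0$, apply the lemma to $\mathbb E[\Theta u_t(x)]$, for each $\Theta$ in the unit ball of the dual of $L^q$. For the derivatives, use $\partial^\alpha u=\partial^\alpha\mathcal Vu+\partial^\alpha g$ and Lemma 6(3), noting that $\partial^\alpha$ falls only on $f_x$.

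## 6. Uniform fluctuation bounds

**Lemma 9.** *For all $\varepsilon,q>0$, $\ \sup_t\mathbb P(W_1(\mu_t,m_t)>\varepsilon)\le C_{\varepsilon,q}N^{-q}$.*

*Proof.* First let $t\le t_0$, with $t_0$ fixed. Couple the particles synchronously with i.i.d. solutions of (2), whose empirical measure is $\bar\mu_t$. Grönwall's lemma gives
$$W_2(\mu_t,\bar\mu_t)\le C_{t_0}\int_0^tW_1(\bar\mu_s,m_s)\,ds.$$
All moments of $m_s$ are bounded. So [FG, Theorem 2] gives $\mathbb P(W_2(\bar\mu_s,m_s)>\varepsilon)\le C_{\varepsilon,q}N^{-q}$ for all $\varepsilon$ and $q$, uniformly in $s$. By Cauchy–Schwarz, the same bound holds for $\mathbb E(W_2(\bar\mu_s,m_s)-\varepsilon)_+$. Markov's inequality now proves the claim on $[0,t_0]$, even for $W_2$.

For large times, let $E=\{z:W_1(\mu_z,m_\pi)\ge\varepsilon/2\}$. By Lemma 4 and (i), $\hat G_N(E)\le Ce^{-c_1N}$.

Let $O_\delta=\{z:W_2(\mu_z,m_\pi)\le\delta\}$. By Lemma 4 and the fourth moment bound, $\hat G_N(O_\delta)\ge\frac12$ for large $N$. After relabelling, any two points of $O_\delta$ are within distance $2\delta\sqrt N$.

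Apply Lemma 6(1) to the symmetric function $P^N_\tau\mathbf 1_E$, and integrate over $z'\in O_\delta$. For $z\in O_\delta$ and all $\tau\ge0$,

$$\big(P^N_{\tau+1}\mathbf 1_E(z)\big)^2\le2e^{4C\delta^2N}\hat G_N(E)\le Ce^{-c_1N/2},$$

provided $\delta\le\varepsilon$ is small enough. Choose $t_0$ with $W_2(m_t,m_\pi)\le\delta/2$ for all $t\ge t_0$. For $t\ge t_0+1$, the Markov property gives

$$\mathbb P(W_1(\mu_t,m_t)>\varepsilon)\le\mathbb P\big(W_2(\mu_{t_0},m_{t_0})>\delta/2\big)+Ce^{-c_1N/4}.$$

The finite-time estimate on $[0,t_0+1]$ completes the proof. ∎

Put $\eta_t=\mu_t-m_t$ and $\xi_t=b_{\mu_t}-b_{m_t}$, so that $\xi_t(x)=\eta_t(f_x)$. Fix $t$ and $g\in\mathcal C^1_p$, and let $\varphi_s=P_{s,t}g$. Then $m_s(\varphi_s)$ is constant in $s$. Itô's formula, after mollifying $g$ if necessary, gives for $r\le t$

$$\eta_r(\varphi_r)=\eta_0(\varphi_0)+\int_0^r\mu_s(\xi_s\cdot\nabla_y\varphi_s)\,ds+\frac\sigma N\sum_{i=1}^N\int_0^r\nabla_y\varphi_s(Z_i)\cdot dB_i. \tag{24}$$

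**Proposition 10.** *Let $p,q\ge1$. Uniformly in $t$, in $g\in\mathcal C^1_p$, and in deterministic vector fields $\psi$ with components in $\mathcal C^1_1$,*

$$\mathbf N_q(\xi_t)+\|\eta_t(g)\|_q\le\frac{C_{p,q}}{\sqrt N},\qquad\|\eta_t(\xi_t\cdot\psi)\|_q\le\frac{C_q}N.$$

*Proof.* We may assume $q>2d$. The first and last terms on the right of (24) are $O(N^{-1/2})$ in $L^q$, uniformly in $t$. This follows from Lemmas 5 and 6 and the Marcinkiewicz–Zygmund and Burkholder–Davis–Gundy inequalities.

Take $g=\partial_x^\alpha f_x$ and $r=t$ in (24), and split $\mu_s=m_s+\eta_s$. The $m_s$ part is $\partial^\alpha(\mathcal V\xi)_t(x)$, with $\nu_s=m_s$. For the other part, Lemma 6(3) gives

$$|\eta_s(\xi_s\cdot\nabla_y\varphi_s)|\le Ce^{-c(t-s)}[\xi_s]\,\Delta_s,\qquad\Delta_s:=\sup_{\phi\in\mathcal C^1_{3/2}}\eta_s(\phi).$$

Cutting off $\phi$ at radius $L\ge1$ gives
$$\Delta_s\le CL^{3/2}W_1(\mu_s,m_s)+CL^{-1/2}(1+M_s).$$
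By Lemmas 5 and 9, $\sup_s\mathbb P(\Delta_s>\varepsilon)$ decays faster than any power of $N$.

Both $\Delta_s$ and $\|\partial^\alpha\xi_s\|_\infty$ are at most $C(1+M_s)$. So $\sup_s\mathbf N_q(\xi_s)$ is finite, and by (22),
$$\|[\xi_s]\Delta_s\|_q\le C\varepsilon\,\mathbf N_q(\xi_s)+C_\varepsilon N^{-1/2}.$$
Now (23) gives $\sup_t\mathbf N_q(\xi_t)\le C\varepsilon\sup_t\mathbf N_q(\xi_t)+C_\varepsilon N^{-1/2}$. Taking $\varepsilon$ small proves the bound on $\xi$.

For general $g\in\mathcal C^1_p$, the drift in (24) is at most $Ce^{-c(t-s)}[\xi_s]\,\mu_s(\langle z\rangle^{p+1})$. Hölder's inequality gives the bound on $\eta_t(g)$.

Finally, by (7),

$$\eta_t(\xi_t\cdot\psi)=\int\Lambda\xi_t(u)\cdot\eta_t\big(\Gamma(\cdot-u)\psi\big)\,du.$$

The components of $z\mapsto\langle u\rangle^{d+1}\Gamma(x-u)\psi(z)$ lie in $C\,\mathcal C^1_{d+2}$, uniformly in $u$. By the bounds already proved, with exponent $2q$, the integrand has $L^q$ norm at most $C\langle u\rangle^{-d-1}/N$. ∎

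## 7. Filtering: (i) implies (ii), (3) and (4)

Fix $k\le N$. Let $(\mathcal G_t)$ be the augmented filtration of $(Z_1,\dots,Z_k)$. A hat denotes the optional projection on this filtration; for instance $\hat\xi_t(x)=\mathbb E[\xi_t(x)|\mathcal G_t]$.

The filtration is generated by the tagged initial data and the observations $B_i+\sigma^{-1}\int_0^\cdot\xi_s(X_i)\,ds$, $i\le k$. We use two standard facts from nonlinear filtering [FKK].

First, the innovations
$$I_i=B_i+\sigma^{-1}\int_0^\cdot(\xi_s-\hat\xi_s)(X_i(s))\,ds,\qquad i\le k,$$
are independent $\mathcal G$-Brownian motions. Thus

$$dY_i=\big(b_{m_t}(X_i)-\gamma Y_i+\hat\xi_t(X_i)\big)dt+\sigma\,dI_i,\qquad i\le k. \tag{25}$$

Second, let $dS=a_s\,ds+\sum_{i\le N}\beta_i(s)\cdot dB_i$. Then

$$\hat S_t=\hat S_0+\int_0^t\hat a_s\,ds+\sum_{i\le k}\int_0^t\Big(\hat\beta_i(s)+\sigma^{-1}\mathrm{Cov}\big(S_s,\xi_s(X_i)\,\big|\,\mathcal G_s\big)\Big)\cdot dI_i. \tag{26}$$

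The square-integrability hypotheses of [FKK] hold below, because all moments are bounded.

**Proposition 11.** *For every $q$, $\ \sup_t\mathbf N_q(\hat\xi_t)\le C_q\sqrt k/N$.*

*Proof.* Let $q\ge2$. Fix $t$, $x$ and $\alpha$, and work with one component at a time. Put $\varphi_s=P_{s,t}\partial_x^\alpha f_x$ and $S_s=\eta_s(\varphi_s)$. Apply (26) to (24). The left side is $\partial^\alpha\hat\xi_t(x)$. We estimate the three terms on the right in $L^q$.

*Initial term.* By independence,
$$\hat S_0=\frac1N\sum_{i\le k}\big(\varphi_0(Z_i(0))-m_0(\varphi_0)\big).$$
Its norm is at most $C\sqrt k/N$.

*Drift.* We have $a_s=m_s(\xi_s\cdot\nabla_y\varphi_s)+\eta_s(\xi_s\cdot\nabla_y\varphi_s)$. Since $m_s$ and $\varphi_s$ are deterministic, the projection of the first part integrates to $\partial^\alpha(\mathcal V\hat\xi)_t(x)$. By Lemma 6(3) and Proposition 10, the second part has norm at most $Ce^{-c(t-s)}/N$. So does its projection.

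*Martingale.* Here $\beta_i=\frac\sigma N\nabla_y\varphi_s(Z_i)$, which has norm at most $Ce^{-c(t-s)}/N$. By Lemma 6, $\varphi_s-m_s(\varphi_s)$ lies in $Ce^{-c(t-s)}\mathcal C^1_1$. So Proposition 10 and (22) give

$$\|S_s\|_{2q}\le\frac{Ce^{-c(t-s)}}{\sqrt N},\qquad\|\xi_s(X_i)\|_{2q}\le\|[\xi_s]\|_{4q}\,\|\langle X_i\rangle\|_{4q}\le\frac C{\sqrt N}.$$

The conditional covariance therefore also has norm at most $Ce^{-c(t-s)}/N$. There are $k$ orthogonal stochastic integrals. By Burkholder–Davis–Gundy, their sum has norm at most $C\sqrt k/N$.

We have shown that $\hat\xi=\mathcal V\hat\xi+g$ with $\sup_t\mathbf N_q(g_t)\le C\sqrt k/N$. Now apply (23). ∎

**Proof of (ii).** By (25), the tagged particles form a $v$-forced process with $v_t=(\hat\xi_t(X_i))_{i\le k}$. By Proposition 11, (22) and Lemma 5,

$$\mathbb E|v_t|^2\le k\,\|[\hat\xi_t]\|_4^2\,\|\langle X_1\rangle\|_4^2\le C\frac{k^2}{N^2}. \tag{27}$$

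Put $H_t=H(m_t^{k,N}|m_t^{\otimes k})$, so that $H_0=0$. By (19), $H_t\le Ck^2/N^2$ for $t\le T$. By Lemma 7(2), $H_{t+T}\le\frac12H_t+Ck^2/N^2$ for all $t$. This proves (ii).

**Proof of (3).** The total variation bound is Pinsker's inequality. For $t\ge T$, the $W_2$ bound follows from Lemma 7(3), tensorisation and Talagrand's inequality. For $t\le T$, couple (25) with the unforced equation driven by the same $I_i$, and use Grönwall's lemma with (27).

**Proof of (4).** Put $u_t=b_{m_t}-b_\pi$. Differentiating $s\mapsto m_\pi(P_{s,t}f_x)$ gives

$$u_t(x)=(m_0-m_\pi)(P_{0,t}f_x)+\int_0^tm_\pi\big(u_s\cdot\nabla_yP_{s,t}f_x\big)\,ds.$$

The first term is $O(e^{-ct})$ by Lemma 6(2). So Lemma 8, with $\nu_s=m_\pi$, gives $\|u_t\|_\infty\le Ce^{-ct}$.

Relative to the stationary flow $m_\pi$, the tagged particles are forced by $v_t'=((\hat\xi_t+u_t)(X_i))_{i\le k}$, and
$$\mathbb E|v'_t|^2\le C(ke^{-ct}+k^2/N^2).$$
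Lemma 6(4) gives $H(m_1^{k,N}|m_\pi^{\otimes k})\le Ck$. Iterating Lemma 7(2) for the stationary flow, and using (19) at intermediate times, gives (4).

## 8. The converse: (ii) implies (i)

Only the case $k=2$ of (ii) is needed.

**Convergence to a minimiser.** By Lemma 5, the family $(m_t)$ is tight. Let $\nu$ be any limit point as $t\to\infty$. Since $m_t^{N,N}\to\hat G_N$, lower semicontinuity of the entropy gives, for the two-particle marginal,

$$H(\hat G_N^{(2)}|\nu^{\otimes2})\le C/N^2. \tag{28}$$

Thus, under $\hat G_N$, the empirical measure converges weakly in probability to $\nu$. This determines $\nu$, so $m_t\to\nu$. By Lemma 4(1), $\nu=m_\pi$ for some minimiser $\pi$.

**Stability.** Define $\bar U$, $Q_N$ and $\mathcal Z_N$ with this $\pi$. Under $\pi^{\otimes2}$, the function $\bar U$ is centred and has an exponential moment. So $\log\pi^{\otimes2}(e^{\lambda\bar U})\le C\lambda^2$ for small $|\lambda|$. The entropy inequality with $\lambda=\pm c/N$, together with (28), gives $|G_N^{(2)}(\bar U)|\le C/N$. Therefore

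$$G_N(Q_N)=\tfrac{N-1}2\,G_N^{(2)}(\bar U)+\tfrac12\,G_N\big(\bar U(x_1,x_1)\big)=O(1).$$

Since $0\le H(G_N|\pi^{\otimes N})=-G_N(Q_N)-\log\mathcal Z_N$, the sequence $\mathcal Z_N$ is bounded. By Lemma 4(2), $\pi$ is stable.

**Uniqueness.** Let $\pi'$ be any minimiser. By (6),

$$H(\pi'^{\otimes N}|G_N)=N\big(\mathcal F(\pi')-\mathcal F(\pi)\big)+\log\mathcal Z_N+O(1)=O(1).$$

Hence events whose $G_N$-probability tends to $0$ also have $\pi'^{\otimes N}$-probability tending to $0$. The empirical measure therefore converges to $\pi$ under $\pi'^{\otimes N}$. By the law of large numbers, $\pi'=\pi$. This completes the proof of Theorem 2. ∎

## References

- [AL] M. Arnese, D. Lacker, *Sharp propagation of chaos for mean field Langevin dynamics, control, and games*, arXiv:2603.10988.
- [AS] S. Aida, D. Stroock, *Moment estimates derived from Poincaré and logarithmic Sobolev inequalities*, Math. Res. Lett. 1 (1994).
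- [Ba] S. Banerjee, *Metastability and sharp propagation-of-chaos thresholds for mean-field interacting diffusions on the circle*, arXiv:2610.08755.
- [BBD] R. Bauerschmidt, T. Bodineau, B. Dagallier, *A criterion on the free energy for log-Sobolev inequalities in mean-field particle systems*, arXiv:2503.24372.
- [BD] A. Bernou, M. Duerinckx, *Uniform-in-time estimates on corrections to mean field for interacting Brownian particles*, arXiv:2405.19306.
- [BGL] D. Bakry, I. Gentil, M. Ledoux, *Analysis and Geometry of Markov Diffusion Operators*, Springer, 2014.
- [CGW] P. Cattiaux, A. Guillin, L. Wu, *A note on Talagrand's transportation inequality and logarithmic Sobolev inequality*, Probab. Theory Related Fields 148 (2010).
- [CLRW] F. Chen, Y. Lin, Z. Ren, S. Wang, *Uniform-in-time propagation of chaos for kinetic mean field Langevin dynamics*, arXiv:2307.02168.
- [CNZ] S. Chewi, A. Nitanda, M. S. Zhang, *Uniform-in-N log-Sobolev inequality for the mean-field Langevin dynamics with convex energy*, preprint, 2024.
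- [DGPS] M. Delgadino, R. Gvalani, G. Pavliotis, S. Smith, *Phase transitions, logarithmic Sobolev inequalities, and uniform-in-time propagation of chaos for weakly interacting diffusions*, arXiv:2112.06304.
- [DT] F. Delarue, A. Tse, *Uniform in time weak propagation of chaos on the torus*, Ann. Inst. H. Poincaré Probab. Statist. (2025).
- [EN] K.-J. Engel, R. Nagel, *One-Parameter Semigroups for Linear Evolution Equations*, Springer, 2000.
- [FG] N. Fournier, A. Guillin, *On the rate of convergence in Wasserstein distance of the empirical measure*, Probab. Theory Related Fields 162 (2015).
- [FKK] M. Fujisaki, G. Kallianpur, H. Kunita, *Stochastic differential equations for the non linear filtering problem*, Osaka J. Math. 9 (1972).
- [GLM] A. Guillin, P. Le Bris, P. Monmarché, *Convergence rates for the Vlasov–Fokker–Planck equation and uniform in time propagation of chaos in non convex cases*, arXiv:2105.09070.
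- [GLWZ] A. Guillin, W. Liu, L. Wu, C. Zhang, *Uniform Poincaré and logarithmic Sobolev inequalities for mean field particle systems*, arXiv:1909.07051.
- [GM] A. Guillin, P. Monmarché, *Uniform long-time and propagation of chaos estimates for mean field kinetic particles in non-convex landscapes*, arXiv:2003.00735.
- [GW] A. Guillin, F.-Y. Wang, *Degenerate Fokker–Planck equations: Bismut formula, gradient estimate and Harnack inequality*, J. Differential Equations 253 (2012).
- [GWX] Y. Gong, Z. Wang, P. Xie, *Uniform-in-time propagation of chaos for second order interacting particle systems*, arXiv:2409.02435.
- [HKMR] X. Huang, E. Kopfer, P. Monmarché, P. Ren, *Uniform hypercontractivity and log-Sobolev inequality and applications for non-equilibrium kinetic system*, arXiv:2507.02518.
- [HM] M. Hairer, J. Mattingly, *Yet another look at Harris' ergodic theorem for Markov chains*, Progr. Probab. 63 (2011).
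- [La] D. Lacker, *Hierarchies, entropy, and quantitative propagation of chaos for mean field diffusions*, arXiv:2105.02983.
- [LL] D. Lacker, L. Le Flem, *Sharp uniform-in-time propagation of chaos*, arXiv:2205.12047.
- [M1] P. Monmarché, *Generalized Γ calculus and application to interacting particles on a graph*, Potential Anal. 50 (2019).
- [M2] P. Monmarché, *Uniform log-Sobolev inequalities for mean field particles beyond flat-convexity*, arXiv:2409.17901.
- [M3] P. Monmarché, *Equivalence between N-particle log-Sobolev inequalities and non-linear Łojasiewicz inequalities for a class of mean field systems*, arXiv:2609.06574.
- [MRW] P. Monmarché, Z. Ren, S. Wang, *Time-uniform log-Sobolev inequalities and applications to propagation of chaos*, arXiv:2401.07966.
- [RW] Z. Ren, S. Wang, *Size of chaos for Gibbs measures of mean field interacting diffusions*, arXiv:2411.14236.
- [Sc] K. Schuh, *Global contractivity for Langevin dynamics with distribution-dependent forces and uniform in time propagation of chaos*, arXiv:2206.03082.
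- [Se] R. Serfling, *Approximation Theorems of Mathematical Statistics*, Wiley, 1980.
- [SW] S. Wang, *Uniform log-Sobolev inequalities for mean field particles with flat-convex energy*, arXiv:2408.03283.
- [Sz] A.-S. Sznitman, *Topics in propagation of chaos*, Lecture Notes in Math. 1464 (1991).
- [Wa] F.-Y. Wang, *Hypercontractivity and applications for stochastic Hamiltonian systems*, J. Funct. Anal. 272 (2017).
- [WWW] R. Wang, X. Wang, L. Wu, *Sanov's theorem in the Wasserstein distance: a necessary and sufficient condition*, Statist. Probab. Lett. 80 (2010).
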